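\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newcounter{intro}
\renewcommand{\theintro}{\Alph{intro}}
\newtheorem{introthm}[intro]{Theorem}
\newtheorem{introcor}[intro]{Corollary}
\newtheorem{introconjecture}[intro]{Conjecture}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\Db}{D^b_{\operatorname{coh}}}
\newcommand{\Dq}{D_{\operatorname{Qcoh}}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\Gen}[1]{\overline{\langle #1\rangle}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
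\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\perf}{perf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title[Local bounds for generation]{Local bounds for generation in derived categories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{derived categories, strong generator, Rouquier dimension, jet schemes, log canonical threshold, Dennis trace}

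\begin{document}

\begin{abstract}
We bound the Rouquier dimension of an arbitrary quasi-projective scheme in characteristic zero by two local invariants: its depth and the growth rate of its jet schemes. In particular, the Rouquier dimension of a Cohen--Macaulay variety exceeds its Krull dimension by an amount that is at most linear in the local embedding codimension, whatever the dimension and the equations may be. The same bounds hold for strong $\oplus$-generation. The proof descends generation from a noncommutative resolution of small local dimension, and uses algebraic $K$-theory to pass from local to global at a constant cost.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $X$ be a Noetherian scheme. An object $G$ of $\Db(X)$ is a \textit{strong generator} if a bounded number of cones, together with shifts, finite sums and summands, suffices to build every object from $G$ \cite{BVdB}. The least such bound, over all $G$, is the \textit{Rouquier dimension} $\dim\Db(X)$ \cite{Rouquier}. It is at least the Krull dimension \cite{Rouquier,Mifune}, and much of the subject is organized around the following conjecture from \cite{Orlov}.

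\begin{introconjecture}\label{conj:orlov}
If $X$ is a smooth quasi-projective variety, then $\dim\Db(X)=\dim X$.
\end{introconjecture}

For such $X$, Rouquier proved the bound $2\dim X$ \cite{Rouquier}, and Olander proved the variant of Conjecture~\ref{conj:orlov} in which countably many generators are allowed \cite{Olander}.

For singular schemes, the Rouquier dimension is known to be finite in great generality \cite{Rouquier,Neeman,Aoki}, but its size is poorly understood. Lank \cite{Lank} showed that finiteness can be tested on an affine cover and that generators descend along proper surjections $\pi\colon Y\to X$. The bound obtained there is a product of the generation time of an object $G$ on $Y$ and the level of $\cO_X$ with respect to $\R\pi_\ast G$, and the second factor is hard to control. Other bounds are confined to special singularities or involve lengths, such as Loewy lengths and delta invariants \cite{Rouquier,Hara,LO}. These grow with the degrees of the equations.

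This leaves a basic question: how far can a singular variety be from the equality in Conjecture~\ref{conj:orlov}, and what governs the difference? We show that it is bounded by two local invariants. For a nonempty scheme $X$ of finite type over a field, let $J_m(X)$ be its scheme of $m$-jets, and set
\[
\lambda(X)=\sup_{m\ge0}\frac{\dim J_m(X)}{m+1},\qquad
\delta(X)=\min_{x\in X\text{ closed}}\operatorname{depth}\cO_{X,x}.
\]
One has $\delta(X)\le\dim X\le\lambda(X)$, with equalities for a smooth variety. Our main result, restated as Theorem~\ref{thm:main}, makes no assumption on the singularities.

\begin{introthm}\label{introthm:main}
Let $X$ be a nonempty quasi-projective scheme over a field of characteristic zero. Put $\ell=\lfloor\lambda(X)\rfloor$ and $\delta=\delta(X)$. Then
\[
\dim\Db(X)\le \ell+4(\ell-\delta)+4 .
\]
Moreover, if arbitrary coproducts are allowed, then the same number of cones builds all of $\Dq(X)$ from one object of $\Db(X)$.
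\end{introthm}

The number $\lambda(X)$ is at most the largest embedding dimension of a point of $X$. Hence the bound does not grow with the degrees of the equations, and the Krull dimension enters it with the coefficient $1$ of Conjecture~\ref{conj:orlov}. The following is part of Corollary~\ref{cor:edim}.

\begin{introcor}\label{introcor:cm}
Let $X$ be a singular, equidimensional, Cohen--Macaulay quasi-projective scheme over a field of characteristic zero. If the embedding dimension of every closed point is at most $\dim X+c$, then
\[
\dim X\le\dim\Db(X)\le\dim X+5c-1 .
\]
\end{introcor}

An error term linear in $c$ is unavoidable; see Example~\ref{ex:sharp}. We do not claim that the constants are optimal. In particular, for smooth varieties our method gives $\dim X+2$ and not the equality of Conjecture~\ref{conj:orlov}.

The proof is a descent argument in the spirit of \cite{Lank}, with two new ingredients. The first shows that globalizing a local homological bound costs two cones, independently of the dimension. It is a special case of Theorem~\ref{thm:global}.

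\begin{introthm}\label{introthm:global}
Let $Y$ be a smooth quasi-projective $\Q$-scheme, and let $\cA$ be a connective dg $\cO_Y$-algebra with bounded coherent homology. Suppose that $\Ext^i$ vanishes for $i>r$ between simple modules over the stalks of $\cA$ at closed points. Then there is a perfect $\cA$-module from which every perfect $\cA$-module can be built with $r+2$ cones.
\end{introthm}

Here the obstruction to generation is a Hochschild class. We lift it to $K$-theory by Goodwillie's theorem \cite{Goodwillie} and Zariski descent \cite{TT}. We then deduce from Barwick's theorem of the heart \cite{Barwick} that a class coming from $K_j$ is killed by $j+2$ ghost maps. The auxiliary category used in this step is modeled on Pstr\k{a}gowski's synthetic spectra \cite{Pstragowski}.

The second ingredient, Theorem~\ref{thm:resolution}, supplies the algebra $\cA$. We embed $X$ in a smooth variety, form its derived preimage in a log resolution, and filter that by a version of Deligne's d\'ecalage \cite{Deligne} indexed by divisors. The algebra $\cA$ is an Auslander algebra of this filtration, like those of Kuznetsov and Lunts \cite{KL}. Its number of vertices grows with the multiplicities of the exceptional divisor, but its local dimension does not. A twist by the relative canonical divisor then cancels the contribution of the ambient space. This last device is familiar from the Brian\c{c}on--Skoda theorem; see \cite{LS} and the derived version in \cite{MMRS}.

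\begin{notation}
Complexes are graded homologically, and \textit{connective} means that $H_i=0$ for $i<0$. Tensor products are derived. For a quasi-coherent dg $\cO_Y$-algebra $\cA$, we write $D(Y,\cA)$ for the category of left $\cA$-modules in $\Dq(Y)$; its compact objects are the \textit{perfect} modules. The positive part of a divisor $D$ is $D_+$.
\end{notation}

\section{Generation}\label{sec:generation}

This section collects the facts on generation and on jet schemes that are used later.

\begin{definition}(\cite{BVdB,Rouquier})
Let $\cG$ be a set of objects in a triangulated category. Then $\gen{\cG}_1$ consists of the summands of finite sums of shifts of members of $\cG$, and $\gen{\cG}_n$ consists of the summands of extensions of an object of $\gen{\cG}_1$ by an object of $\gen{\cG}_{n-1}$. Allowing all small coproducts gives $\Gen{\cG}_n$. Thus $\dim\Db(X)\le n-1$ if and only if $\Db(X)=\gen{G}_n$ for some $G$. A map $g$ is a \textbf{$\cG$-ghost} if $\Hom(G[i],g)=0$ for all $G\in\cG$ and all $i$.
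\end{definition}

\begin{remark}\label{rmk:ghost}
Suppose that the category has small coproducts and that $\cG$ consists of compact objects. Let $\alpha\colon F\to F'$ be a map.
\begin{enumerate}
\item The map $\alpha$ factors through an object of $\Gen{\cG}_n$ if and only if $g\alpha=0$ for every composite $g$ of $n$ $\cG$-ghosts. Indeed, such a composite kills all maps from $\Gen{\cG}_n$. Conversely, coning off all maps from shifts of members of $\cG$, $n$ times in succession, gives such a composite whose fiber is in $\Gen{\cG}_n$. See \cite[\S3]{Christensen}.
\item If these conditions hold and $F$ is compact, then $\alpha$ factors through an object of $\gen{G}_n$, where $G$ is a finite sum of members of $\cG$. See \cite[\S2.2]{BVdB} or \cite[Proposition 3.13]{Rouquier}.
\end{enumerate}
\end{remark}

\begin{remark}\label{rmk:LO}
Let $X$ be a Noetherian scheme and $G\in\Db(X)$. If $\perf X\subseteq\gen{G}_n$, then $\Db(X)=\gen{G}_n$. This is the main theorem of \cite{LO}.
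\end{remark}

\begin{remark}\label{rmk:jets}
Let $X$ be a nonempty closed subscheme of a smooth $n$-dimensional variety $W$ in characteristic zero, with $X\ne W$. Let $\pi\colon Y\to W$ be a log resolution, and write $\pi^{-1}(X)=E=\sum a_iE_i$ and $K_{Y/W}=\sum k_iE_i$. The log canonical threshold is $\lct(W,X)=\min_i (k_i+1)/a_i>0$. Musta\c{t}\u{a} \cite{Mustata} proved that
\[
\lct(W,X)=n-\lambda(X),
\]
and that the supremum defining $\lambda(X)$ is attained. (Both sides are unchanged by extending the ground field.) Consequently,
\begin{equation}\label{eq:lct}
aE\le K_{Y/W}\quad\text{for every integer } 0\le a<n-\lambda(X).
\end{equation}
By the Auslander--Buchsbaum formula, $\cO_X$ has projective dimension at most $n-\delta(X)$ over $\cO_W$ at every point.
\end{remark}

\section{Local-to-global generation}\label{sec:global}

This section shows that a local bound on homological dimension gives almost the same bound on generation time. We need a version for maps, which improves when the target is highly connective.

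\begin{definition}
Let $\cA$ be a connective dg $\cO_Y$-algebra with bounded coherent homology. We say that $\cA$ has \textbf{local dimension at most $r$} if $\Ext^i_{\cA_y}(U,V)=0$ for all $i>r$, all closed points $y\in Y$, and all simple $H_0(\cA_y)$-modules $U,V$.
\end{definition}

\begin{theorem}\label{thm:global}
Let $k$ be a field, and let $S\subseteq k$ be a smooth $\Q$-subalgebra of dimension $b$. Let $Y$ be a smooth quasi-projective $\Q$-scheme with a morphism to $\Spec S$, and denote base change along $S\to k$ by a subscript $k$. Suppose that $\cA$ has local dimension at most $r$. Let $\alpha\colon\cA\to\cM$ be a map of $\cA$-bimodules in $\Dq(Y)$, where $H_i(\cM)=0$ for $i<a$, and assume $r-a\ge b$. Then there is a perfect $G\in D(Y_k,\cA_k)$ such that, for every $F\in D(Y_k,\cA_k)$, the map
\[
\alpha_F\colon F\to\cM_k\otimes_{\cA_k}F
\]
factors through an object of $\Gen{G}_{r-a-b+3}$.
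\end{theorem}

\begin{example}
Taking $S=k=\Q$ and $\alpha=\mathrm{id}$ gives Theorem~\ref{introthm:global}, by Remark~\ref{rmk:ghost}. A smooth quasi-projective $k$-variety $X$ has the form $Y_k$ with $\dim Y=\dim X+b$. Taking $\cA=\cM=\cO_Y$ gives $\dim\Db(X)\le\dim X+2$.
\end{example}

\subsection{Proofs}

We work with stable $\infty$-categories and write $\map$ for mapping spectra. For $\Q$-algebras, $\THH$ is Hochschild homology $\HH$ over $\Q$.

\begin{remark}\label{rmk:K}
The following results will be used.
\begin{enumerate}
\item Nonconnective $K$-theory, $\mathrm{TC}$ and $\THH$ are localizing invariants, and the Dennis trace $\tr\colon K\to\mathrm{TC}\to\THH$ is a map of localizing invariants \cite{BGT}. For dg $\Q$-algebras, (integral) $\mathrm{TC}$ is negative cyclic homology $\mathrm{HC}^-$ over $\Q$.
\item The fiber $K^{\inf}$ of $K\to\mathrm{TC}$ inverts every map of connective algebras that is surjective on $H_0$ with nilpotent kernel \cite{Goodwillie,DGM}; see also \cite[\S3]{LT}.
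\item For a stable category with a bounded t-structure, the inclusion of the heart is an isomorphism on $K_i$ for $i\ge0$ \cite{Barwick}.
\item Let $\mathcal E$ be a small abelian category. Restriction identifies the $\infty$-category of exact functors from $D^b(\mathcal E)$ to a stable category with that of exact functors from $\mathcal E$ \cite[Corollary 7.4.12]{BCKW}.
\item Let $\Phi$ be a colimit-preserving endofunctor of a compactly generated stable category $\cP$. Its trace $\THH(\cP,\Phi)$ is the $\THH$ of any set of compact generators with coefficients in $\map(-,\Phi-)$. The trace is exact in $\Phi$ and cyclically invariant \cite{HSS}.
\end{enumerate}
\end{remark}

Let $R$ be a dg $\Q$-algebra and $R^e=R\otimes_\Q R^{\op}$. Call a map $g$ of $R$-bimodules a \textbf{pointwise ghost} if $H\otimes_Rg\otimes_RG$ is zero on homology for all perfect right modules $H$ and perfect left modules $G$. By duality, this says that $g$ is a ghost for the set of all bimodules $G\otimes_\Q H$ with $G,H$ perfect. Every module is a filtered colimit of perfect ones, so the vanishing then holds for arbitrary $G$ and $H$. It follows that pointwise ghosts are preserved by tensoring with a bimodule and by restriction along a map of algebras.

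\begin{lemma}\label{lem:trace}
Let $j\ge1$ and $x\in K_j(R)$. Let $R\to N_0$ be a map of bimodules, and let $N_0\to N_1\to\dots\to N_{j+2}$ be pointwise ghosts. Then $\tr(x)$ maps to zero in $\HH_j(R,N_{j+2})$.
\end{lemma}

\begin{proof}
Put $\cD=\perf R$. Let $\cD_{\ge0}$ be the spectral category with the same objects and with mapping spectra $\tau_{\ge0}\map(F,F')$. A bimodule $N$ gives the $\cD$-bimodule $N(F,F')=F^\vee\otimes_RN\otimes_RF'$. Truncating pointwise, set
\[
T^i(N)=\THH(\cD_{\ge0},\tau_{\ge i}N).
\]
This spectrum has homotopy in degrees $\ge i$, and there are natural maps $T^{i+1}(N)\to T^i(N)\to\HH(R,N)$. If $N\to N'$ is a pointwise ghost, then $\tau_{\ge i}N\to\tau_{\ge i}N'$ is zero on $\pi_i$, so it lifts to $\tau_{\ge i+1}N'$ as a map of $\cD_{\ge0}$-bimodules. Hence $T^{-1}(R)\to\HH(R,N_{j+2})$ factors through $T^{j+1}(N_{j+2})$, and is zero on $\pi_j$. It therefore suffices to lift $\tr(x)$ to $\pi_jT^{-1}(R)$.

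Let $\cP$ be the category of functors from $\cD^{\op}$ to spectra that preserve finite products, with its pointwise t-structure. It is compactly generated by the objects $\nu F=\tau_{\ge0}\map(-,F)$, and $\map(\nu F,Z)=Z(F)$. The exact functors form the subcategory $\Ind\cD$. Its inclusion preserves colimits and has a left adjoint $L$, with $L\nu F=F$.

For a fiber sequence $F'\to F\to F''$, the total cofiber of $\nu F'\to\nu F\to\nu F''$ is the discrete functor
\[
\operatorname{coker}\bigl(\Hom(-,F)\to\Hom(-,F'')\bigr).
\]
These cokernels are precisely the finitely presented functors on the homotopy category of $\cD$. Since that category has weak kernels, they form an abelian category $\mathcal E$, closed under kernels, cokernels and extensions of additive functors. The thick subcategory $\cN\subseteq\cP$ generated by $\mathcal E$ therefore consists of compact objects and has a bounded t-structure with heart $\mathcal E$. A functor in $\cP$ is exact if and only if it is right orthogonal to $\cN$. Thus $\Ind\cN\to\cP\to\Ind\cD$ is a localization sequence.

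Define an autoequivalence $\Phi$ of $\cP$ by $(\Phi Z)(F)=Z(F[-1])[-1]$. Applying $Z$ to the square that exhibits $F[-1]$ as the loop object of $F$ gives a natural transformation $\theta\colon\mathrm{id}\to\Phi$. On $\nu F$ it is the map $\tau_{\ge0}\map(-,F)\to\tau_{\ge-1}\map(-,F)$, whose cofiber lies in $\cN$. Hence $L\theta$ is an equivalence, and $\THH(\cP,\Phi)=T^{-1}(R)$. Also $\Phi(\mathcal E)=\mathcal E[-1]$. Compose the localization triangle of endofunctors of $\cP$ with $\theta$ and take traces. By Remark~\ref{rmk:K}(5), this gives a map of fiber sequences
\[
\begin{array}{ccccc}
\THH(\cN)&\to&\THH(\cP,\mathrm{id})&\to&\HH(R)\\
\downarrow{\scriptstyle\theta}&&\downarrow{\scriptstyle\theta}&&\|\\
\THH(\Ind\cN,\Phi)&\to&T^{-1}(R)&\to&\HH(R).
\end{array}
\]
The obstruction to lifting $\tr(x)$ is thus $\theta(\tr(\partial x))$, where $\partial x\in K_{j-1}(\cN)$ is the boundary of $x$.

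By Remark~\ref{rmk:K}(4), the inclusion of $\mathcal E$ extends to an exact functor $\rho\colon D^b(\mathcal E)\to\cN$. By (3), $\partial x$ comes from $K_{j-1}(D^b(\mathcal E))$. Mapping spaces from objects of $\mathcal E$ to objects of $\mathcal E[-1]$ are contractible, so $\theta$ is null as a natural transformation on $\mathcal E$. By (4), $\theta\rho\colon\rho\to\Phi\rho$ is null too. The map $\THH(D^b(\mathcal E))\to\THH(\Ind\cN,\Phi)$ that it induces is therefore null, and the obstruction vanishes.
\end{proof}

\begin{lemma}\label{lem:smooth}
Let $Y$ and $\cA$ be as in Theorem~\ref{thm:global}, and let $\Lambda$ be the algebra of sections of $\cA$ over an affine open $\Spec O$. Then $\Lambda$ is a perfect $\Lambda^e$-module, and $\R\!\Hom_{\Lambda^e}(\Lambda,\Lambda^e)$ has homology in degrees $\ge-r$.
\end{lemma}

\begin{proof}
The homology of $\Lambda^e$ is finite over the Noetherian ring $O^e$. Hence $\Lambda$ has a semifree resolution with finitely many generators in each degree, and $\Ext^i_{\Lambda^e}(\Lambda,N)$ is finite over $O^e$ for each finite $H_0(\Lambda^e)$-module $N$. We claim that it vanishes for $i>r$.

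Since $\Q$ is perfect, a simple $N$ is a summand of $\Hom_\Q(U,V)$ for some simple $H_0(\Lambda)$-modules $U,V$. We have $\Ext^i_{\Lambda^e}(\Lambda,\Hom_\Q(U,V))=\Ext^i_\Lambda(U,V)$, so the claim holds when $N$ has finite length. In general, induct on the dimension of the support, and fix a maximal ideal $\mathfrak m$ of $O^e$. After dividing $N$ by its $\mathfrak m$-power torsion, some $f\in\mathfrak m$ is injective on $N$. The claim for $N/fN$ makes $f$ surjective on $\Ext^i_{\Lambda^e}(\Lambda,N)$. This module therefore vanishes at $\mathfrak m$, by Nakayama's lemma.

Choose a triangle $P\to\Lambda\to C$, where $P$ is finite semifree on generators in degrees $0,\dots,r-1$ and $H_i(C)=0$ for $i<r$. Then $\Ext^i_{\Lambda^e}(C,N)=0$ for $i>r$ as well. Choose a finite free module $P'$ and a map $P'[r]\to C$ that is onto on $H_r$. Its cone has bounded, finitely generated homology in degrees $>r$, so the map from $C$ to this cone is zero. Thus $C$ is a summand of $P'[r]$, and both assertions follow.
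\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Let $P$ be a compact generator of $\Dq(Y)$. For an $\cA$-bimodule $\cN$ in $\Dq(Y)$, put $\Gamma\cN=\R\Gamma(Y,P^\vee\otimes\cN\otimes P)$. Then $R=\Gamma\cA$ is a dg $S$-algebra with $D(Y,\cA)\simeq D(R)$, and $D(Y_k,\cA_k)\simeq D(R_k)$ by flat base change. Likewise $D(Y\times_\Q Y,\cA^e)\simeq D(R^e)$, where $\cA^e=\cA\boxtimes\cA^{\op}$. This equivalence takes $\Delta_\ast\cN$ to $\Gamma\cN$, and it respects tensor products and duals of bimodules. Put $M=\Gamma\cM$ and $q=r-a$.

\smallskip
\textit{Step 1: the map $\alpha$ as a Hochschild class.}
By Lemma~\ref{lem:smooth}, the $\cA^e$-module $\Delta_\ast\cA$ is locally perfect, hence compact. By duality for the closed immersion $\Delta$, its dual is $\Delta_\ast\Theta$, where
\[
\Theta=\R\mathcal{H}om_{\Delta^\ast\cA^e}(\cA,\Delta^!\cA^e)
\]
is an $\cA$-bimodule in $\Dq(Y)$. The same lemma places the homology of $\Theta$ in degrees $\ge-r$. Hence $\cN=(\Theta\otimes_\cA\cM)[q]$ is connective. Put $N=\Gamma\cN$. Since $R$ is a perfect bimodule with dual $\Gamma\Theta$, there is an isomorphism
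\begin{equation}\label{eq:HH}
\Hom_{D(R^e)}(R,M')\cong\HH_q(R,\Gamma\Theta[q]\otimes_RM'),
\end{equation}
natural in $M'$. Let $w\in\HH_q(R,N)$ be the class corresponding to $\alpha\colon R\to M$.

\smallskip
\textit{Step 2: lifting to $K$-theory.}
Form the trivial square-zero extensions $\cA'=\cA\oplus\cN$ and $R'=\Gamma\cA'=R\oplus N$. By Remark~\ref{rmk:K}(2), the map $\cA'\to\cA$ induces an equivalence on $K^{\inf}$ over each affine open. Localizing invariants of perfect modules satisfy Zariski Mayer--Vietoris \cite{TT}. Induction on the size of an affine cover of the separated scheme $Y$ gives $K^{\inf}(R')\simeq K^{\inf}(R)$. Thus every class in the kernel of $\mathrm{HC}^-_\ast(R')\to\mathrm{HC}^-_\ast(R)$ comes from $K_\ast(R')$.

Represent $w$ by a sum of normalized Hochschild chains $m\otimes a_1\otimes\dots\otimes a_s$ with $m\in N$ and $a_i\in R$, and regard it as a cycle for $R'$. Let $B$ be the Connes operator. Then $Bw$ is a Hochschild cycle killed by $B$, and it maps to zero over $R$. It therefore defines a class in the kernel above, so $Bw=\tr(x)$ for some $x\in K_{q+1}(R')$.

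The projection $D\colon R'\to N$ is a derivation, and so gives a map of $R'$-bimodules $R'\to N[1]$. Up to signs, the induced map
\[
\HH_{q+1}(R')\to\HH_q(R',N)\to\HH_q(R,N)
\]
sends $c_0\otimes\dots\otimes c_s$ to $\bar c_0D(c_1)\otimes\bar c_2\otimes\dots\otimes\bar c_s$, where bars denote images in $R$. Among the terms of $B(m\otimes a_1\otimes\dots\otimes a_s)$, only $1\otimes m\otimes a_1\otimes\dots\otimes a_s$ survives. So $\tr(x)$ maps to $\pm w$.

\smallskip
\textit{Step 3: the bound over $\Q$.}
Let $g\colon M\to M'$ be a composite of $q+3$ pointwise ghosts. Then so is $\Gamma\Theta[q+1]\otimes_Rg$, also as a map of $R'$-bimodules. Lemma~\ref{lem:trace}, applied to $R'$ with $j=q+1$, shows that this map kills $w$. By \eqref{eq:HH}, $g\alpha=0$. By Remark~\ref{rmk:ghost}, $\alpha$ factors through $\gen{G_0\otimes_\Q H}_{q+3}$ for some perfect modules $G_0$ and $H$.

Put $S'=S\otimes_\Q k$, so that $R\otimes_SS'=R\otimes_\Q k$. Tensoring the factorization with any $F\in D(R\otimes_SS')$ shows that $F\to M\otimes_RF$ factors through $\Gen{G_0\otimes_SS'}_{q+3}$.

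\smallskip
\textit{Step 4: removing the parameters.}
We adapt the Koszul ghost maps used for lower bounds in \cite{Rouquier,Oppermann}. Let $\widehat S$ be the complete local ring of $S'$ at the point given by multiplication $S'\to k$. It is regular of dimension $b$, with residue field $k$. The map $S\to\widehat S$ extends to the fraction field of $S$. As $k$ is formally smooth over that field, it extends further to a coefficient field $k\to\widehat S$. Thus $\widehat S\cong k[[t_1,\dots,t_b]]$, with $S$ acting through $k$.

Put $G=G_0\otimes_Sk$, and let $\iota\colon D(R_k)\to D(R_k\otimes_k\widehat S)$ be restriction along $t_i\mapsto0$. Regard $F\in D(R_k)$ as a module over $R\otimes_SS'$, apply Step 3, and extend scalars along $S'\to\widehat S$. Since $k\otimes_{S'}\widehat S=k$, we find that $\iota\alpha_F$ factors through $\Gen{G\otimes_k\widehat S}_{q+3}$.

A map is a $(G\otimes_k\widehat S)$-ghost exactly when its restriction to $R_k$ is a $G$-ghost. So $\iota$ preserves ghosts. Let $\xi_1,\dots,\xi_b$ be a basis of $\Ext^1_{\widehat S}(k,k)$, and put $\xi=\xi_1\cdots\xi_b$. For any $F'$, the map $F'\otimes_k\xi_i\colon\iota F'\to\iota F'[1]$ is a ghost, because it restricts to zero. If $g$ is a composite of $q+3-b$ $G$-ghosts starting at the target of $\alpha_F$, then Remark~\ref{rmk:ghost} gives $(g\alpha_F)\otimes_k\xi=0$. Now apply $k\otimes_{\widehat S}-$. Since $\xi$ induces an isomorphism $\operatorname{Tor}^{\widehat S}_b(k,k)\to\operatorname{Tor}^{\widehat S}_0(k,k)$, we obtain $g\alpha_F=0$. One more application of Remark~\ref{rmk:ghost} finishes the proof.
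\end{proof}

\section{Resolutions of small local dimension}\label{sec:resolution}

This section constructs the algebra and the bimodule to which Theorem~\ref{thm:global} will be applied. Let $Y$ be a smooth $\Q$-variety of dimension $n$, and let $E$ be a nonzero effective divisor whose irreducible components are smooth.

\begin{definition}
Let $A$ be a graded-commutative dg $\cO_Y$-algebra in nonnegative degrees, with $A_0=\cO_Y$. We say that $A$ is \textbf{diagonal along $E$} if it is a bounded complex of vector bundles, and each stalk is, as a complex, a direct sum of two-term complexes
\begin{equation}\label{eq:summand}
\cO y\to\cO z,\qquad dy=fz,\qquad \deg z=h\ge0,
\end{equation}
with $0\le\dv f\le E$, and with $\dv f=E$ when $h=0$.
\end{definition}

\begin{theorem}\label{thm:resolution}
Let $a\ge0$ and $t\ge1$. Suppose that $A$ is diagonal along $E$ and that $A_j=0$ for $j>a+t$. Then there are a connective dg $\cO_Y$-algebra $\cA$ with bounded coherent homology, an idempotent $e\in\cA$, an algebra map $A\to e\cA e$, and a map of bimodules $\alpha\colon\cA\to\cM$, such that:
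\begin{enumerate}
\item $\cA$ has local dimension at most $n+4t-3$;
\item $H_i(\cM)=0$ for $i<a$;
\item in the derived category of $A$-bimodules, the inclusion $A\to A(aE)$ factors through $A\to e\cA e\to e\cM e$.
\end{enumerate}
\end{theorem}

The point is that the bound in (1) depends neither on the multiplicities of $E$ nor on $a$.

\subsection{Proofs}

For an effective divisor $D$ supported on $E$, set
\[
A^D_j=A_j\bigl(-(D-jE)_+\bigr)\subseteq A_j,\qquad F^D_j=\{x\in A_j^D: dx\in A^D_{j-1}\}.
\]

\begin{lemma}\label{lem:filtration}
The subcomplexes $F^D\subseteq A$ decrease with $D$ and have the following properties.
\begin{enumerate}
\item $F^0=A$, $F^D_0=\cO_Y(-D)$, and $F^D\cdot F^{D'}\subseteq F^{D+D'}$.
\item At each point, $F^D$ is the direct sum, over the summands \eqref{eq:summand}, of the complexes
\[
\cO\bigl(-(D-hE-\dv f)_+\bigr)\,y\to\cO\bigl(-(D-hE)_+\bigr)\,z .
\]
\item If $D\ge iE$, then the summands in (2) with $h<i$ are acyclic.
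\end{enumerate}
\end{lemma}

\begin{proof}
We have $A^D_i\cdot A^{D'}_j\subseteq A^{D+D'}_{i+j}$, so (1) follows from the Leibniz rule. An element $gy$ lies in $F^D$ if and only if
\[
\dv g\ge(D-(h+1)E)_+\quad\text{and}\quad\dv g+\dv f\ge(D-hE)_+ .
\]
Since $0\le\dv f\le E$, these amount to $\dv g\ge(D-hE-\dv f)_+$. This proves (2). In (3) we have $D-hE\ge E\ge\dv f$, so the displayed map is an isomorphism.
\end{proof}

Write $E=E_1+\dots+E_m$ as a sum of prime divisors, with repetitions. Extend this sequence periodically, and put $D_u=E_1+\dots+E_u$ for $u\ge0$. Thus $D_0=0$ and $D_{u+m}=D_u+E$. Put $D(s,u)=(D_u-D_s)_+$ and $T=tm$. For $1\le s,u\le T$, define
\[
\cA(s,u)=F^{D(s,u)}/F^{D_u},\qquad
\cM(s,u)=\bigl(F^{aE+D(s,u)}/F^{aE+D_u}\bigr)(aE).
\]
We have $D(s,u)+D(u,v)\ge D(s,v)$ and $D_s+D(s,u)\ge D_u$. By Lemma~\ref{lem:filtration}(1), multiplication in $A$ therefore makes $\cA$ a dg category with objects $1,\dots,T$, and makes $\cM$ a bimodule over it. We identify $\cA$ with the algebra $\bigoplus_{s,u}\cA(s,u)$, so that left modules are covariant functors. Let $e$ be the idempotent of the object $T$. Since $\cO_Y(-aE)\cdot F^D\subseteq F^{aE+D}$, there are inclusions $F^D\subseteq F^{aE+D}(aE)$, and these induce $\alpha$.

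To study the local dimension, fix a closed point of $Y$, with local ring $O$ and residue field $\kappa$. The stalk of $\cA$ is zero off $E$, so assume that the point lies on $E$. If $E_u$ misses the point, then the object $u$ is isomorphic to $u-1$ (or is zero, if $u=1$). Up to Morita equivalence we may discard these $E_u$. This changes $m$ and $T$, but not $t$. Then each $E_u$ has a local equation $x_u$ that is part of a regular system of parameters of $O$.

Let $\cB$ be the dg category over $O$ with objects all integers $u\ge0$ and with $\cB(s,u)=F^{D(s,u)}$. Let $\cH$ be its degree zero part, so that $\cH(s,u)=O(-D(s,u))$, and put $P_s=\cH(s,-)$. An $\cH$-module $N$ is a sequence of $O$-modules $N(u)$ with \textit{upward} maps $N(u-1)\to N(u)$ and \textit{downward} maps $N(u)\to N(u-1)$, whose composites in both orders are $x_u$. Let $S_u$ be the $\cB$-module with value $\kappa$ at $u$ and zero elsewhere.

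\begin{lemma}\label{lem:H}
The following hold for $\cH$-modules.
\begin{enumerate}
\item For $s\ge1$, the module $S_s$ has a resolution of length at most $n+1$ by finite sums of modules $P_v$.
\item Let $j\ge1$ and $w=\max\{1,j-1\}$. The degree $j$ part $\cB_j(s,-)$ has a resolution of length at most $1$ by finite sums of modules $P_v$ with $v\ge s+wm$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The cokernel of the inclusion $P_{s-1}\subseteq P_s$ is zero below $s$. From $s$ onward it is $O/x_s$, with invertible upward maps. Tensor it with the Koszul complex on the other $n-1$ parameters. This gives a resolution of length $n$ of the module $Q_s$ that is zero below $s$ and is $\kappa$ from $s$ onward, with invertible upward maps. Now use the exact sequence $0\to Q_{s+1}\to Q_s\to S_s\to0$.

(2) By Lemma~\ref{lem:filtration}(2), $\cB_j(s,-)$ is a direct sum of modules of the form
\[
L(u)=O\bigl(-(D_u-D_s-C)_+\bigr),
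\]
where $C=jE$ or $C=(j-1)E+\dv f$. In all cases $C\ge wE$; for $j=1$ this uses that $\dv f=E$ when $h=0$. Between $u-1$ and $u$, exactly one of the two structure maps of $L$ is invertible. Orient that edge in the direction of the invertible map. The edges point downward for $u\le s+wm$, and upward for large $u$. So there are finitely many sources $\sigma_1<\dots<\sigma_p$, all at least $s+wm$, and exactly one sink $\rho_i$ between $\sigma_i$ and $\sigma_{i+1}$.

Choose generators of the $L(\sigma_i)$. Those of $L(\sigma_i)$ and $L(\sigma_{i+1})$ both map to generators of $L(\rho_i)$, which differ by a unit. These relations give a complex
\[
0\to\bigoplus_{i=1}^{p-1}P_{\rho_i}\to\bigoplus_{i=1}^pP_{\sigma_i}\to L\to0 .
\]
To check exactness at a vertex $u$, choose a source $\sigma_l$ with an oriented path to $u$. Then $P_{\sigma_l}(u)\to L(u)$ is invertible. A component $P_\rho(u)\to P_\sigma(u)$ of the first map is invertible whenever $\rho$ lies between $\sigma$ and $u$. Pair $\rho_i$ with $\sigma_i$ for $i<l$, and with $\sigma_{i+1}$ for $i\ge l$. The map $\bigoplus_iP_{\rho_i}(u)\to\bigoplus_{i\ne l}P_{\sigma_i}(u)$ then consists of two triangular blocks with invertible diagonal entries. Exactness follows.
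\end{proof}

\begin{lemma}\label{lem:B}
For $s\ge1$ and $u\ge0$, one has $\Ext^i_\cB(S_s,S_u)=0$ when $i>n+1+4\lfloor u/m\rfloor$.
\end{lemma}

\begin{proof}
Let $\cU\subseteq D(\cH)$ be the closure under extensions of the objects $P_v[i]$ with $i\le n+1+4\lfloor v/m\rfloor$. Every $N\in\cU$ satisfies $\Ext^i_\cH(N,S_u)=0$ for $i>n+1+4\lfloor u/m\rfloor$. By Lemma~\ref{lem:H}(1), $S_s\in\cU$.

The $\cH$-bimodule $(\cB/\cH)[1]$ has a finite filtration with quotients $\cB_j[j+1]$ for $j\ge1$. By Lemma~\ref{lem:H}(2), the complex $\cB_j[j+1]\otimes_\cH P_v[i]$ is an iterated extension of objects $P_{v'}[i']$ with $v'\ge v+wm$ and $i'\le i+j+2$. Since $j+2\le4w$ for every $j\ge1$, the functor $(\cB/\cH)[1]\otimes_\cH-$ preserves $\cU$.

Define $\cB$-modules by $N_0=S_s$ and $N_{p+1}=\operatorname{cone}(\cB\otimes_\cH N_p\to N_p)$. Over $\cH$ this map is split by the unit, so $N_{p+1}\cong(\cB/\cH)[1]\otimes_\cH N_p$ in $D(\cH)$. Hence $N_p$ lies in $\cU$ and has homology in degrees $\ge p$. For $i$ in the stated range,
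\[
\Ext^i_\cB(\cB\otimes_\cH N_p,S_u)=\Ext^i_\cH(N_p,S_u)=0 .
\]
So $\Ext^i_\cB(N_{p+1},S_u)\to\Ext^i_\cB(N_p,S_u)$ is onto for all $p$. These groups vanish for $p>i$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:resolution}]
The algebra $\cA$ is a bounded complex of coherent sheaves in nonnegative degrees. By Lemma~\ref{lem:filtration}, the summands with $h<a$ contribute acyclic complexes to $\cM(s,u)$, and the other summands lie in degrees $\ge a$. This proves (2).

Every summand of $A$ has $h<a+t$, so $F^{(a+t)E}$ is acyclic. We obtain maps
\[
e\cM e=\bigl(F^{aE}/F^{(a+t)E}\bigr)(aE)\longrightarrow\bigl(A/F^{(a+t)E}\bigr)(aE)\xleftarrow{\ \sim\ }A(aE),
\]
compatible with the maps from $A$. This proves (3).

For (1), work over $O$ as above. The algebra $H_0(\cA)$ is a quotient of the part of $\cH$ on the objects $1,\dots,T$. These objects are pairwise nonisomorphic and have local endomorphism rings. So the simple $H_0(\cA)$-modules are $S_1,\dots,S_T$.

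Let $\cB'\subseteq\cB$ be the full subcategory on $0,\dots,T$. An $\cA$-module gives a $\cB'$-module that vanishes at $0$, and by definition there are exact sequences
\[
0\to\cB'(0,-)\to\cB'(s,-)\to\cA(s,-)\to0 .
\]
Hence $\R\!\Hom_{\cB'}(\cA(s,-),N)=N(s)$ for every $\cA$-module $N$, and $D(\cA)\to D(\cB')$ is fully faithful. It remains to show that $\Ext^i_{\cB'}(S_s,S_u)=0$ for $1\le s\le T$, $0\le u\le T$ and $i>n+4t-3$.

Suppose first that $u<T$. For $v>T$, the restriction of $\cB(v,-)$ to $\cB'$ is $\cB'(T,-)$. The right Kan extension of $S_u$ from $\cB'$ to $\cB$ thus has value $S_u(T)=0$ at $v$, and so it is $S_u$. Therefore $\Ext^i_{\cB'}(S_s,S_u)=\Ext^i_\cB(S_s,S_u)$. Since $\lfloor u/m\rfloor\le t-1$, Lemma~\ref{lem:B} gives the required vanishing.

For $u=T$, let $C$ be the right Kan extension to $\cB'$ of the module $\kappa$ over $\cB'(0,0)=A$. Since $\cB'(v,0)=A$ for all $v$, the module $C$ has value $\kappa$ at every object, and its upward maps are zero. So there is an exact sequence $0\to C'\to C\to S_T\to0$, where $C'$ is an iterated extension of $S_0,\dots,S_{T-1}$. We have $\R\!\Hom_{\cB'}(S_s,C)=0$, because $S_s(0)=0$. Thus $\Ext^i_{\cB'}(S_s,S_T)\cong\Ext^{i+1}_{\cB'}(S_s,C')$, which vanishes by the previous case.
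\end{proof}

\section{Upper bounds on Rouquier dimension}\label{sec:bounds}

This section descends the bound of Theorem~\ref{thm:global} from the algebra of Theorem~\ref{thm:resolution} to a singular scheme.

\begin{theorem}\label{thm:main}
Let $X$ be a nonempty quasi-projective scheme over a field $k$ of characteristic zero, and put $N=5\lfloor\lambda(X)\rfloor-4\delta(X)+5$. Then there is an object $G\in\Db(X)$ with
\[
\Db(X)=\gen{G}_N\qquad\text{and}\qquad\Dq(X)=\Gen{G}_N .
\]
\end{theorem}

\begin{corollary}\label{cor:edim}
Let $X$ be as in Theorem~\ref{thm:main}. Let $\varepsilon$ be the largest embedding dimension of a closed point of $X$, and assume that $\varepsilon>\dim X$.
\begin{enumerate}
\item One has $\dim\Db(X)\le5\varepsilon-4\delta(X)-1$.
\item If $X$ is Cohen--Macaulay and equidimensional of dimension $d$, then
\[
d\le\dim\Db(X)\le d+5(\varepsilon-d)-1\le d+5\mu-6,
\]
where $\mu$ is the largest multiplicity of a closed point.
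\end{enumerate}
\end{corollary}

We give some examples before turning to the proofs.

\begin{example}
A Cohen--Macaulay subscheme $X$ of pure codimension two in a smooth quasi-projective variety satisfies $\dim\Db(X)\le\dim X+9$. Likewise, a reduced curve whose points have embedding dimension at most three has Rouquier dimension at most $10$, however large its delta invariants are.
\end{example}

\begin{example}\label{ex:sharp}
A finite-dimensional commutative local $k$-algebra of embedding dimension $c\ge1$ has Rouquier dimension at most $5c-1$, regardless of its Loewy length. For $X=\Spec k[x_1,\dots,x_c]/(x_1^2,\dots,x_c^2)$, we have $\delta(X)=0$ and $\lambda(X)=c/2$, while $\dim\Db(X)\ge c-1=2\lambda(X)-1$ by \cite{BIKO}. So the linear growth in Theorem~\ref{thm:main} and Corollary~\ref{cor:edim} cannot be improved. We do not know the best coefficient of $\lambda(X)$; it lies between $2$ and $5$.
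\end{example}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Embed $X$ as a closed subscheme of an open subset $W\subseteq\mathbb P^n_k$, with $n>\dim X$. Put $\ell=\lfloor\lambda(X)\rfloor$ and
\[
p=n-\delta(X),\qquad a=n-\ell-1,\qquad t=p-a=\ell-\delta(X)+1 .
\]
Then $t\ge1$, and $0\le a<n-\lambda(X)$ by Remark~\ref{rmk:jets}. Note that $n+4t-a=N$.

Choose a smooth $\Q$-subalgebra $S\subseteq k$, an open subset $W_0\subseteq\mathbb P^n_S$ and a closed subscheme $X_0\subseteq W_0$ whose base changes to $k$ are $W$ and $X$. Let $b=\dim S$. Every coherent sheaf on $W_0$ is a quotient of a vector bundle. By successively killing homology, we obtain a graded-commutative dg algebra resolution $\cF\to\cO_{X_0}$ in which $\cF_0=\cO_{W_0}$ and every $\cF_j$ is a vector bundle. Let $\pi\colon Y\to W_0$ be a projective log resolution of the product of the nonzero ideals of minors of the differentials $d_1,\dots,d_p$ of $\cF$ \cite{Hironaka}. Each of these ideals becomes invertible on $Y$. In particular, $E=\pi^{-1}(X_0)$ is a divisor with smooth components. The variety $Y$ has dimension $n+b$.

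Let $A$ be the quotient of $\pi^\ast\cF$ by the dg ideal $\tau_{\ge p}\pi^\ast\cF$. We check that $A$ is diagonal along $E$. A matrix over a local domain whose ideals of minors are all principal can be diagonalized by row and column operations. So at each point, and for $j\le p$, the cycles $Z_j\subseteq\pi^\ast\cF_j$ have a free complement $C_j$. The homology of $\pi^\ast\cF$ is a module over $H_0=\cO_E$. Hence, for $j<p$, the map $C_{j+1}\to Z_j$ is an injection of free modules whose cokernel is killed by the equation of $E$. Diagonalizing these maps gives the decomposition \eqref{eq:summand} of $A$.

Apply Theorem~\ref{thm:resolution} to $A$, $a$ and $t$. The resulting algebra $\cA$ has local dimension at most $r=n+b+4t-3$, and $r-a-b+3=N$. From now on everything is base changed along the flat map $S\to k$, and we omit the subscript. By Theorem~\ref{thm:global}, there is a perfect $\cA$-module $G'$ such that every map $\alpha_{F'}\colon F'\to\cM\otimes_\cA F'$ factors through $\Gen{G'}_N$.

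Now $\pi\colon Y\to W$ is a log resolution of $(W,X)$. Since $\cO_X$ has projective dimension at most $p$, the homology of $\pi^\ast\cF$ vanishes in degrees $>p$. In degree $p$ it is a torsion subsheaf of a vector bundle, so it vanishes there too. Thus $\pi^\ast\cF\to A$ is a quasi-isomorphism. Identify $\Dq(X)$ with $D(W,\cF)$, and consider the adjoint functors
\[
\Phi\colon\Dq(X)\rightleftarrows D(Y,\cA)\colon\Psi,\qquad
\Phi F=\cA e\otimes_A\mathbb L\pi^\ast F,\qquad \Psi F'=\R\pi_\ast(eF').
\]
The functor $\Psi$ preserves coproducts, so $\Phi$ preserves compact objects. The object $G=\Psi G'$ lies in $\Db(X)$, because $G'$ has bounded coherent homology and $\pi$ is proper.

Let $F\in\Dq(X)$. Theorem~\ref{thm:resolution}(3) and the projection formula give maps in $\Dq(X)$
\[
F\to\Psi\Phi F\xrightarrow{\ \Psi\alpha_{\Phi F}\ }\Psi(\cM\otimes_\cA\Phi F)
=\R\pi_\ast(e\cM e\otimes_A\mathbb L\pi^\ast F)\to\R\pi_\ast\cO_Y(aE)\otimes_{\cO_W}F,
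\]
whose composite is induced by $\cO_W\to\R\pi_\ast\cO_Y(aE)$. By \eqref{eq:lct}, we have $aE\le K_{Y/W}$. The Grothendieck trace $\R\pi_\ast\cO_Y(K_{Y/W})\to\cO_W$ therefore splits $\cO_W\to\R\pi_\ast\cO_Y(aE)$: the composite endomorphism of $\cO_W$ is the identity on a dense open set, hence everywhere. So the identity of $F$ factors through $\Psi\alpha_{\Phi F}$, and $F\in\Gen{G}_N$.

If $F$ is perfect, then $\Phi F$ is compact, and $\alpha_{\Phi F}$ factors through $\gen{G'}_N$ by Remark~\ref{rmk:ghost}(2). Hence $\perf X\subseteq\gen{G}_N$, and Remark~\ref{rmk:LO} gives $\Db(X)=\gen{G}_N$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:edim}]
A nonempty geometric fiber of $J_{m+1}(X)\to J_m(X)$ is a torsor under a tangent space of $X$. Thus $\dim J_m(X)\le\dim X+m\varepsilon<(m+1)\varepsilon$. The supremum defining $\lambda(X)$ is attained, so $\lfloor\lambda(X)\rfloor\le\varepsilon-1$, and (1) follows from Theorem~\ref{thm:main}.

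In (2) we have $\delta(X)=d$, which gives the middle inequality. The last one is Abhyankar's inequality $\varepsilon-d\le\mu-1$ for Cohen--Macaulay local rings \cite{Abhyankar}. For the first, take an affine open $\Spec R\subseteq X$. Restriction to it is essentially surjective on bounded derived categories, and $\dim D^b(\operatorname{mod}R)\ge\dim R$ by \cite{Mifune}.
\end{proof}

\end{document}
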